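\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincor}[maintheorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\db}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\area}{area}
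\DeclareMathOperator{\Imm}{Im}
\DeclareMathOperator{\Ree}{Re}

\begin{document}

\title{Monotonicity and straightening of smooth multimodal maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the level sets of topological entropy are connected in every family of $C^r$ multimodal maps, $r>7$, close to the family of real polynomials with real critical points. In particular, entropy is monotone in every smooth family close to the quadratic one. We also prove that a $C^r$ multimodal map whose periodic orbits are hyperbolic can be deformed to a nearby polynomial inside its conjugacy class.
\end{abstract}

\maketitle

\section{Introduction}

In this paper a \emph{$C^r$ multimodal map} is a self-map $f=Q\circ\psi$ of $I=[-1,1]$. Here $\psi$ is an increasing $C^r$ diffeomorphism of $I$, and $Q$ is a real polynomial with $Q(\partial I)\subset\partial I$ whose critical points all lie in $(-1,1)$. This is the usual class of maps with non-flat critical points of integer order, $Q$ being the polynomial with the critical values of $f$.

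Fix $b\ge1$. Let $\cP$ be the space of those polynomials $Q:I\to I$ that have degree $b+1$, have $b$ distinct critical points, and take a prescribed value at $-1$. For $b=1$ this is the quadratic family, along which topological entropy is monotone \cite{MT}. Milnor conjectured that for every $b$ the level sets of entropy in $\cP$, called \emph{isentropes}, are connected. This was proved by Milnor and Tresser \cite{MTr} for $b=2$, and by Bruin and van Strien \cite{BvS} in general. The proofs rest on holomorphic rigidity, and leave open whether the phenomenon survives a smooth perturbation of the family. We show that it does.

A \emph{$C^r$ family of size $\eps$} is a family $f_Q=Q\circ\psi_Q$, where $Q\mapsto\psi_Q\in C^r(I)$ is a $C^1$ map with $\|\psi_Q-\id\|_{r}+\|D_Q\psi_Q\|\le\eps$. It is defined on the neighbourhood $\cO$ of $\cP$ described in Section \ref{S:maps}.

\begin{maintheorem}[Monotonicity]\label{A}
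Given $b\ge1$ and $r>7$ there exist $\eps_0>0$ and $C>0$ such that, for every $C^r$ family of size $\eps\le\eps_0$:
\begin{enumerate}
\item Each isentrope $\{Q\in\cP:h_{top}(f_Q)=h\}$ is connected.
\item If $Q\in\cP$ and $\max_I|Q'|\ge1/2$, then $f_Q$ is conjugate on $I$ to some $P\in\cP$ with $\|P-Q\|\le C\eps$. The conjugacy extends to a $(1+C\eps)$-quasiconformal homeomorphism of the plane.
\end{enumerate}
\end{maintheorem}

The maps excluded from the second conclusion are contractions.

\begin{maincor}\label{B}
Let $g_a:I\to I$, $a\in[1,4]$, satisfy $g_a(\pm1)=-1$. If $(a,x)\mapsto g_a(x)$ is close enough to $\frac a2(1-x^2)-1$ in the $C^{11}$ topology, then $a\mapsto h_{top}(g_a)$ is non-decreasing.
\end{maincor}

The closest earlier results concern analytic maps. Avila, Lyubich and de Melo \cite{ALM} laminated the space of analytic unimodal maps by hybrid classes, and Clark and van Strien \cite{CvS2} announce monotonicity for real analytic unimodal families close to the quadratic one. Particular non-polynomial families are studied in \cite{LSvS} and \cite{BR}, again through holomorphic extensions. Monotonicity can fail far from polynomials \cite{Br}. To our knowledge Theorem \ref{A} is new even for $b=1$ and $C^\infty$ families. For $C^3$ maps, the quasisymmetry of conjugacies is the subject of \cite{CvS1}. What the second conclusion adds is an estimate which is linear in $\eps$ and does not depend on the combinatorics.

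The same method applies far from $\cP$:

\begin{maintheorem}[Straightening]\label{C}
Let $f$ be a $C^r$ multimodal map, $7<r\le\infty$, all of whose periodic orbits are hyperbolic. Given $\eps>0$ and an integer $k\le r$, there is a $C^r$-continuous path $f_t$, $t\in[0,1]$, of $C^r$ multimodal maps such that:
\begin{enumerate}
\item $f_0=f$, the map $f_1$ is a polynomial, and $\|f_t-f\|_{k}<\eps$ for all $t$.
\item $f_t=h_t\circ f\circ h_t^{-1}$, where $h_t$ preserves the critical points and their orders, and has a $(1+\eps)$-quasiconformal extension to the plane.
\end{enumerate}
\end{maintheorem}

Sullivan conjectured that the conjugacy class of an analytic or smooth interval map with hyperbolic periodic orbits is a connected manifold; see \cite[Section 1.2.6]{CvS1}. Here the class consists of the maps with hyperbolic periodic orbits that are conjugate to the given one by an increasing homeomorphism preserving critical points and their orders. The analytic case is proved in \cite{CvS2}. In the smooth case, the manifold structure is known for infinitely renormalizable unimodal maps of bounded type \cite{dFdMP}. Theorem \ref{C} reduces smooth connectedness to analytic connectedness, and so gives:

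\begin{maincor}\label{D}
For $7<r\le\infty$, the conjugacy class of a $C^r$ multimodal map with hyperbolic periodic orbits is path connected.
\end{maincor}

Corollary \ref{D} is the only statement here whose proof uses the preprint \cite{CvS2}.

\begin{remark}
We do not prove the other half of Sullivan's conjecture, that smooth classes are manifolds. The bound $r>7$ comes from an exponent in Koebe's distortion theorem, and we do not know what happens for $r\le7$.
\end{remark}

\subsection{Strategy of the proof}
The plan comes from the work of Guarino, Martens and de Melo on critical circle maps \cite{GMM}. To pass from analytic to smooth dynamics they use \emph{synchronization}. A perturbation is compensated by moving along a transversal \emph{standard family}, by an amount linear in the size of the perturbation. After that, arbitrarily long orbits stay together, with constants independent of the combinatorics. Their proof uses the order on the circle, which is lost when the map folds. Our version has three ingredients:
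\begin{enumerate}
\item The standard family through $Q\circ\psi$, obtained by varying $Q$.
\item The \emph{key lemma} (Lemma \ref{key}), which replaces the order: an almost invariant quadratic differential with real poles cannot concentrate too fast on the real line.
\item Duality, which turns the key lemma into infinitesimal synchronization (Proposition \ref{solve}). We integrate this as a differential inclusion, whose reachable sets are connected.
\end{enumerate}

The idea of the key lemma is to look at a hyperbolic ball where the concentration is strongest. Almost invariance forces most of its points to return many times. Along a suitable return, the differential is seen to be the square of the derivative of a univalent map. By Koebe's theorem it is then even more concentrated at a larger scale, a contradiction.

\begin{remark}
Several tools are borrowed. The push-forward of quadratic differentials is Thurston's \cite{DH}, and was applied to monotonicity in \cite{Ts} and \cite{LSvS}. The equation $v=\alpha\circ f-f'\alpha$ defines the horizontal vector fields of \cite{ALM}. Univalent line fields are McMullen's \cite{McM}. Asymptotically holomorphic extensions are used in \cite{GSS2} and \cite{GdM}, and their expansion of the hyperbolic metric in \cite{CdFvS}. Proposition \ref{schw} is a multimodal form of a result of \cite{GSS1}.
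\end{remark}

Sections \ref{S:prel} and \ref{S:control} set up the maps and operators. The key lemma is stated in Section \ref{S:rec} and proved in Section \ref{S:key}. Sections \ref{S:std} and \ref{S:sync} deal with standard families and synchronization. Theorem \ref{A} is proved in Section \ref{S:mon} and Theorem \ref{C} in Section \ref{S:classes}. Appendix \ref{app} contains the proof of Proposition \ref{schw}.

We write $z=x+iy$ and $D=\{|z|<4\}$, and $\HH$ is the upper half-plane. The hyperbolic metric of $\C\setminus\R$ is $|dz|/|y|$. The norm of $C^s(I)$ is $\|\cdot\|_s$, and $C^s_0$ is the subspace of functions vanishing at $\pm1$. A function $\mu$ is \emph{symmetric} if $\mu(\bar z)=\overline{\mu(z)}$. Plane integrals are taken with respect to area unless another measure is shown, and $\|\cdot\|_{L^1}$ is the norm of $L^1(\C)$. The letters $C$ and $c$ denote positive constants that may vary. Until Section \ref{S:classes} we assume, as we may, that $7<r<8$, and we fix $p$ with
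\[6<p<r-1.\]

\section{Preliminaries}\label{S:prel}

\subsection{Spaces of polynomials}\label{S:maps}
Fix integers $\ell_1,\dots,\ell_b\ge2$ and boundary values in $\{\pm1\}$. Let $\cQ$ be the set of real polynomials of degree $d=1+\sum(\ell_i-1)$ with these boundary values and with critical points $-1<c_1<\dots<c_b<1$ of orders $\ell_1,\dots,\ell_b$. We do not ask that $Q(I)\subset I$. The set $\cQ$ is a $b$-dimensional manifold. Its tangent space at $Q$ consists of the real polynomials $V$ with
\begin{equation}\label{tan}
\deg V\le d,\qquad V(\pm1)=0,\qquad V(x)-V(c_i)=O(|x-c_i|^{\ell_i-1}).
\end{equation}
In the setting of Theorem \ref{A} all $\ell_i$ equal $2$, and $\cQ$ is open in an affine space. There $\cP=\{Q\in\cQ:Q(I)\subset I\}$, and we put $\cO=\{Q\in\cQ:\max_I|Q|<2\}$.

\subsection{Extensions}
For non-integer $s>1$, Whitney's theorem gives a bounded linear extension operator $E:C^s(I)\to C^s(\C)$ such that $E\varphi$ is symmetric, is supported in $\{|z|\le3\}$, and has holomorphic Taylor polynomials at all real points. Hence $|\db E\varphi|\le C\|\varphi\|_s|y|^{s-1}$.

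A $C^r$ diffeomorphism $\psi_0$ of $I$ is a finite composition of diffeomorphisms $\id+\varphi$ with $\|\varphi\|_r$ small; to see this, subdivide the segment from $\id$ to $\psi_0$. Composing the maps $\id+E\varphi$ we obtain a diffeomorphism $\Psi_0$ of $\C$. For $\psi_0=\id$ we take $\Psi_0=\id$. For $\psi$ close to $\psi_0$ we set
\[\Psi=\Psi_0+E(\psi-\psi_0),\qquad F=Q\circ\Psi.\]
Then $\Psi$ is a symmetric diffeomorphism, equal to the identity for $|z|\ge3$, and $\Theta=\Psi^{\pm1}$ satisfies
\begin{equation}\label{ah}
|\db\Theta|\le C_\psi|y|^{r-1},\qquad|D\db\Theta|\le C_\psi|y|^{r-2}.
\end{equation}
The constant $C_\psi$ is bounded, and $C_\psi\le C\|\psi-\id\|_r$ when $\psi_0=\id$. The map $F$ preserves $\R$ and has real critical values. So its inverse branches are defined on each half-plane, and take values in $\C\setminus\R$.

\subsection{Vector fields and quadratic differentials}
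For symmetric $\mu\in L^\infty(\C)$ let
\[e_w(z)=\frac{w^2-1}{(z-w)(z^2-1)},\qquad\alpha_\mu(w)=-\frac1\pi\int e_w\,\mu.\]
We recall the standard facts. The norm $\|e_w\|_{L^1}$ is bounded for $w\in D$. The vector field $\alpha_\mu$ is symmetric, vanishes at $\pm1$, solves $\db\alpha_\mu=\mu$, and is $O(|w|\log|w|)$ at infinity. On bounded sets it has modulus of continuity $C\|\mu\|_\infty\,t\log(e+1/t)$. Thus on bounded sets of $L^\infty$, weak-$*$ convergence of $\mu$ implies locally uniform convergence of $\alpha_\mu$.

Let $\cD$ be the space of finite sums $q=\sum a_je_{x_j}$ with $a_j\in\R$ and $x_j\in(-1,1)$. For $w\in C^s_0$ put $\langle q,w\rangle=\sum a_jw(x_j)$. We use two weighted norms:
\[W(q)=\int_D|q|\,|y|^{r-2},\qquad N(q)=\sup_D|q|\,|y|^p.\]
Stokes' formula gives $\langle q,w\rangle=-\frac1\pi\int q\,\db Ew$. Therefore
\begin{equation}\label{pair}
|\langle q,w\rangle|\le C\,W(q)\|w\|_{r-1},\qquad|\langle q,w\rangle|\le C_s\,N(q)\|w\|_s\quad(p<s<7).
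\end{equation}
Since $q(z)$ is the pairing of $q$ with $x\mapsto e_x(z)$, we also have
\begin{equation}\label{far}
|q(z)|\le C_\delta\,W(q)(1+|z|)^{-3}\quad\text{if }\dist(z,I)\ge\delta.
\end{equation}

For $H$ equal to $Q$, $\Psi$ or $F$, define $H^*\mu=(\mu\circ H)\,\overline{\partial H}/\partial H$. Let $H_*$ be the contraction of $L^1(\C)$ given by $\int(H_*q)\mu=\int q\,H^*\mu$. Note that $F_*=Q_*\Psi_*$. On $\cD$ we also define
\[\psi_*e_x=\frac{e_{\psi(x)}}{\psi'(x)},\qquad T=Q_*\psi_*.\]

\begin{lemma}\label{error}
For all $q\in\cD$ we have $\|Tq-F_*q\|_{L^1}\le C\,C_\psi W(q)$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{error}]
It is enough to estimate $\psi_*q-\Psi_*q$. With $\Theta=\Psi^{-1}$,
\[\Psi_*q=(q\circ\Theta)(\partial\Theta)^2\big(1-|\db\Theta/\partial\Theta|^2\big).\]
By \eqref{ah}, dropping the last factor costs at most $C\,C_\psi W(q)$ in $L^1$.

Let $R=\psi_*q-(q\circ\Theta)(\partial\Theta)^2$. The poles at the points $\psi(x_j)$ cancel. So $R$ is bounded except for simple poles at $\pm1$, and it is $O(|z|^{-3})$ at infinity. Away from $\pm1$, the distribution $\db R$ is a function $\rho$ supported in $\{|z|\le3\}$, and
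\[|\rho\circ\Psi|\le C\,C_\psi\big(|q'||y|^{r-1}+|q||y|^{r-2}\big).\]
Cauchy's estimate on discs of radius $|y|/4$ gives $\|\rho\|_{L^1}\le C\,C_\psi W(q)$. Finally, the function $R-\frac1\pi\int\rho(w)e_w\,dA(w)$ is integrable on $\C$ and holomorphic off $\pm1$, so it vanishes. Hence $\|R\|_{L^1}\le C\|\rho\|_{L^1}$.
\end{proof}

\subsection{Technical tools}
We use three classical results.

\begin{theorem}[Koebe]\label{koebe}
If $\Phi:\HH\to\C$ is univalent, then $|\Phi'(it)|\ge t^{-3}|\Phi'(i)|$ for all $t\ge1$.
\end{theorem}

\begin{theorem}[Quasiconformal flows \cite{Re}]\label{flow}
Let $\mu_t$, $t\in[0,1]$, be a measurable family of symmetric functions with $\|\mu_t\|_\infty\le\eps$. Then the equation $\dot z=\alpha_{\mu_t}(z)$ has unique solutions, and its flow consists of $e^{2\eps}$-quasiconformal homeomorphisms that preserve $I$.
\end{theorem}

Measurable dependence on $t$ is reduced to continuous dependence by mollifying in $t$ and passing to the limit.

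\begin{theorem}[Differential inclusions {\cite[\S\S7--8]{Fi}}]\label{incl}
Let $Y\subset\R^n$ be open. Let $\cG(t,\xi)\subset\R^n$, for $(t,\xi)\in[0,1]\times Y$, be non-empty, convex and uniformly bounded, with closed graph.
\begin{enumerate}
\item Through each point there is a Lipschitz solution of $\dot\xi\in\cG(t,\xi)$. It can be continued in both directions as long as it stays in a compact subset of $Y$.
\item Suppose that all solutions with $\xi(0)=\xi_0$ stay in one compact subset of $Y$. Then the set $\Gamma(\xi_0)$ of their values at $t=1$ is compact and connected, and $\Gamma$ is upper semicontinuous at $\xi_0$.
\end{enumerate}
\end{theorem}

\section{Controlled maps}\label{S:control}

\begin{definition}\label{defc}
A set of pairs $(Q,\psi)$, with $\psi$ close to some $\psi_0$, is \emph{controlled} if there exist constants $\delta\in(0,1]$, $\kappa>0$ and $K$, a compact set $X\subset I$, and a smooth compactly supported function $u:\R\to\R$, such that each $F=Q\circ\Psi$ has the following properties:
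\begin{itemize}
\item[(C1)] If $\dist(z,X)<\delta$ and $F(z)\notin\R$, then $DF(z)$ expands every vector by at least $1+\kappa y^2$ in the metric $\varrho=e^{-u(x)y^2/3}|dz|/|y|$.
\item[(C2)] If $\dist(z,I\setminus X)<\delta$, then the orbit of $z$ visits each hyperbolic ball of radius $1$ at most $K$ times.
\end{itemize}
\end{definition}

We need two computations. First, let $Q$ be a real polynomial whose critical points are all real, and let $c$ be one of them. For $0\le t\le y$, factoring $Q'$ gives
\[\frac{|Q'(x+it)|}{|Q'(z)|}\le\frac{|x+it-c|}{|z-c|}\le1-\frac{y^2-t^2}{2|z-c|^2}.\]
Since $|\Imm Q(z)|\le\int_0^y|Q'(x+it)|\,dt$, it follows that
\begin{equation}\label{expQ}
\frac{|Q'(z)|\,|y|}{|\Imm Q(z)|}\ge1+\frac{y^2}{3|z-c|^2}.
\end{equation}

Second, let $H$ be $\Psi$ or $F$, and let $SH$ be the Schwarzian derivative of $H|_\R$. Where $H'(x)$ is bounded away from zero, Taylor's formula shows that $DH(z)$ expands hyperbolic lengths by the factor
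\begin{equation}\label{expH}
1-\tfrac13SH(x)\,y^2+O(|y|^3).
\end{equation}
For $H=\Psi$ and $\psi_0=\id$, this factor is $1+O(\|\psi-\id\|_r\,y^2)$.

\begin{lemma}\label{nearpoly}
For small $\eps$, the pairs with $Q\in\cO$ and $\|\psi-\id\|_r\le\eps$ form a controlled set.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{nearpoly}]
Take $X=I$, $u=0$ and $\delta=1$. By \eqref{expQ} and \eqref{expH}, the expansion is at least $(1+cy^2)(1-C\eps y^2)$.
\end{proof}

For general maps we use the following fact, proved in Appendix \ref{app}.

\begin{prop}\label{schw}
Let $f$ be a $C^3$ multimodal map with hyperbolic periodic orbits. Let $X\subset I$ be a compact set that contains no attracting periodic point. Then there is a smooth function $u$ such that $u-(u\circ f)(f')^2-Sf$ is bounded below by a positive constant at the non-critical points of $X$.
\end{prop}

\begin{lemma}\label{nearf}
If $f=Q_0\circ\psi_0$ is a $C^r$ multimodal map with hyperbolic periodic orbits, then some neighbourhood of $(Q_0,\psi_0)$ in $\cQ\times C^r$ is controlled.
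\end{lemma}

\begin{proof}[Proof of Lemma \ref{nearf}]
There are finitely many attracting cycles \cite[Chapter IV, Theorem B]{dMvS}. Choose a common period $n$ and small discs centred at their points, such that for all nearby $F$ the map $F^n$ sends each disc into itself with $\|DF^n\|\le1/2$. On these discs $|\Imm F^n(z)|\le|y|/2$. Let $I\setminus X$ be a much smaller open neighbourhood of the attracting cycles. Then (C2) holds for small $\delta$, with $K=3n$.

Take $u$ from Proposition \ref{schw}. By \eqref{expQ} and \eqref{expH}, near a critical point $c$ of $F$ the $\varrho$-expansion is at least
\[\big(1+c'y^2/|z-c|^2\big)(1-Cy^2),\]
with $c'>0$. This exceeds $1+y^2$ on a disc of fixed radius around $c$. Outside these discs, the $\varrho$-expansion is
\[1+\tfrac13\big(u-(u\circ F)(F')^2-SF\big)(x)\,y^2+O(|y|^3).\]
The coefficient of $y^2$ is bounded below by a positive constant, for $x$ near $X$ and $(Q,\psi)$ near $(Q_0,\psi_0)$. So (C1) holds for small $\delta$.
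\end{proof}

\section{Recurrence}\label{S:rec}

This section and the next one are devoted to the following estimate.

\begin{lemma}[Key lemma]\label{key}
For every controlled set there exists $C>0$ such that, for each of its maps $F$ and each $q\in\cD$,
\[N(q)\le C\big(\|q-F_*q\|_{L^1}+W(q)\big).\]
\end{lemma}

We begin with versions of the theorems of Poincar\'e and Kac for almost invariant differentials. Fix $q\ne0$ and put
\[\lambda=\|q-F_*q\|_{L^1},\qquad dm=|q|\,dA,\qquad\sigma=q/|q|.\]
By definition of $F_*$,
\begin{equation}\label{inv1}
\Big|\int q\,(\mu-F^*\mu)\Big|\le\lambda\quad\text{if }|\mu|\le1.
\end{equation}
Let $0\le\varphi\le1$. Taking $\mu=(1-\varphi)\bar\sigma$ gives $\int(1-\varphi)\circ F\,dm\ge\int(1-\varphi)\,dm-\lambda$, that is,
\begin{equation}\label{inv2}
\int\varphi\circ F\,dm\le\int\varphi\,dm+\lambda.
\end{equation}

Let $B$ be a ball. For $z\in B$ let $\tau_j(z)\le\infty$ be the time of the $j$-th return to $B$. For $n\ge1$ define the \emph{defect}
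\[\Delta_n=1-\Ree\big(\sigma\cdot(F^*)^n\bar\sigma\big)\in[0,2].\]
Put $\Delta^{(j)}(z)=\Delta_{\tau_j(z)}(z)$, with $\Delta^{(j)}(z)=1$ if $\tau_j(z)=\infty$.

\begin{lemma}\label{kac}
For all $j\ge1$ and all measurable $g\ge0$:
\begin{enumerate}
\item $\int_B\Delta^{(j)}\,dm\le j\lambda$. In particular $m(\{\tau_j=\infty\})\le j\lambda$.
\item $\int_B\min\big\{1,\sum_{k<\tau_j}g\circ F^k\big\}\,dm\le j\int g\,dm+j^2\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{kac}]
Let $G$ be the first return map to $B$. For $\mu$ defined on $B$, let $G^*\mu=(F^*)^{\tau_1}\mu$. Pull-backs and compositions by $G$ are set equal to zero at points that do not return.

Suppose $|\mu|\le1$. Extend $\mu$ to $\hat\mu$ on $\C$ by pulling it back along the first entry to $B$, with $\hat\mu=0$ at points that never enter. Then $\hat\mu-F^*\hat\mu$ equals $\mu-G^*\mu$ on $B$ and vanishes elsewhere. By \eqref{inv1}, $|\int_Bq(\mu-G^*\mu)|\le\lambda$. Adding these inequalities for $\mu=(G^*)^i\bar\sigma$, $0\le i<j$, proves (1).

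The same extension, used with \eqref{inv2}, gives
\begin{equation}\label{inv3}
\int_B\varphi\circ G\,dm\le\int_B\varphi\,dm+\lambda\quad\text{if }0\le\varphi\le1.
\end{equation}
Now let $\varphi(z)$ be the minimum of $1$ and the sum of $g$ along the orbit of $z$ before its first entry to $B$, so that $\varphi=0$ on $B$. Let $S=\min\{1,g+\varphi\circ F\}$. Off $B$ we have $S=\varphi$, and on $B$ the function $S$ is the integrand of (2) for $j=1$. By \eqref{inv2},
\[\int_BS\,dm+\int\varphi\,dm=\int S\,dm\le\int g\,dm+\int\varphi\,dm+\lambda.\]
So $\int_BS\,dm\le\int g\,dm+\lambda$. The integrand of (2) is at most $\sum_{i<j}S\circ G^i$, and \eqref{inv3} finishes the proof.
\end{proof}

\section{Univalent line fields}\label{S:key}

\begin{proof}[Proof of Lemma \ref{key}]
Suppose the lemma is false. Then there are sequences $F_n$ and $q_n$ with $N(q_n)=1$ and $\lambda_n+W(q_n)\to0$. We mostly omit the index $n$, and $o(1)$ refers to $n\to\infty$.

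Choose $\zeta_n=x_n+iy_n\in D\cap\HH$ with $y_n^p|q_n(\zeta_n)|\ge1/2$. By \eqref{far}, $\dist(\zeta_n,I)\to0$, and so $y_n\to0$. Along a subsequence, the functions $y_n^p\,q_n(x_n+y_n\zeta)$ converge locally uniformly to a holomorphic function $\hat q$ on $\HH$ with
\begin{equation}\label{limit}
|\hat q(i)|\ge\tfrac12,\qquad|\hat q(\zeta)|\le(\Imm\zeta)^{-p}.
\end{equation}
Fix $\rho<1/10$ such that $\hat q$ has no zeros within hyperbolic distance $3\rho$ of $i$. Let $B_t$ be the hyperbolic ball of radius $t$ centred at $\zeta_n$, and put $B=B_{2\rho}$. The masses $m(B_\rho)$, $m(B)$ and $m(B_1)$ are all comparable to $y_n^{2-p}$. Let
\[M=\big\lceil y_n^{-(p+2)/4}\big\rceil,\qquad M'=\big\lceil y_n^{-(p-2)/2}\big\rceil.\]
Since $p>6$,
\begin{equation}\label{MM}
My_n^2\to\infty,\qquad M/M'\to0,\qquad(M')^2\big(\lambda+W(q)\big)=o\big(m(B)\big).
\end{equation}

\begin{claim}\label{good}
There is a set $A\subset B_\rho$ with $m(A)\ge m(B_\rho)/2$ such that each $z\in A$ has $L=\tau_M(z)<\infty$, and the points $z_k=F^k(z)$, $0\le k\le L$, satisfy:
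\begin{enumerate}
\item $\sum_k|\Imm z_k|^{r-2}=o(1)$, uniformly in $z$.
\item $\dist(z_k,X)<\delta/2$ for all $k$.
\item Fewer than $M'$ of them lie in $B_1$.
\end{enumerate}
\end{claim}

\begin{proof}[Proof of Claim \ref{good}]
Let
\[g=|y|^{r-2}1_D+1_{\{\dist(\cdot,I)\ge\delta/2\}}+\frac1{M'}1_{B_1}.\]
By \eqref{far}, $\int g\,dm\le CW(q)+m(B_1)/M'$. Apply Lemma \ref{kac} with $j=2M$. By \eqref{MM}, both of its bounds are $o(m(B))$. So, outside a set of mass $o(m(B))$, we have $\tau_{2M}<\infty$ and $\sum_{k<\tau_{2M}}g(z_k)=o(1)$. This gives (1) and (3), and shows that $\dist(z_k,I)<\delta/2$. After time $L$ the orbit visits $B$ at least $M>K$ more times. By (C2), none of the points $z_0,\dots,z_L$ is within $\delta$ of $I\setminus X$, which gives (2).
\end{proof}

For $z\in A$, let $\Phi_k$ be the branch of $F^{-(L-k)}$ on $\HH$ that sends $z_L$ to $z_k$. Put $\Phi=\Phi_0$. We call the pair $(L,\Sigma)$, with $\Sigma=\Phi(B)$, the \emph{sheet} of $z$.

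\begin{claim}\label{pull}
Fix $R\ge1$. The following hold for large $n$, uniformly in $z\in A$:
\begin{enumerate}
\item $\Phi_k(B)$ lies within hyperbolic distance $5\rho$ of $z_k$.
\item $\Sigma$ has hyperbolic diameter $o(1)$, and $\Sigma\subset B$.
\item On $B_R$ we have $|\db\Phi|=o(|\partial\Phi|)$ and
\[\prod_{k<L}\frac{\overline{\partial F}}{\partial F}\circ\Phi_k=(1+o(1))\frac{(\partial\Phi)^2}{|\partial\Phi|^2}.\]
\end{enumerate}
\end{claim}

\begin{proof}[Proof of Claim \ref{pull}]
All the $z_k$ have imaginary part $o(1)$. Consider a path of bounded $\varrho$-length starting at $z_k$. It has Euclidean diameter $o(1)$, so (C1) holds along it. Moreover, along it $|y|$ is comparable to $|\Imm z_k|$, and $\varrho$ is $1+o(1)$ times the hyperbolic metric.

Let $\gamma$ be a hyperbolic geodesic from $z_L$ to a point of $B_R$. Applying the previous remark to initial arcs, we see by backward induction that $\Phi_k(\gamma)$ is not $\varrho$-longer than $\Phi_{k+1}(\gamma)$. Since $B$ has diameter $4\rho$, this proves (1). At each of the $M$ times $k<L$ with $z_k\in B$, the length is divided by at least $1+cy_n^2$. Since $My_n^2\to\infty$ and $z\in B_\rho$, we obtain (2).

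At a point of $\Phi_k(B_R)$, by \eqref{ah}, the inverse of $DF$ has the form
\[v\longmapsto\big(v+O(|\Imm z_k|^{r-1})|v|\big)/\partial F.\]
The sum of these errors is $o(1)$. Hence $D\Phi(v)=a\,(v+o(1)|v|)$, where $a=1/\prod_{k<L}\partial F\circ\Phi_k$. The product in (3) is $a/\bar a$, and (3) follows.
\end{proof}

\begin{claim}\label{sheet}
Some sheet satisfies $\int_\Sigma\Delta_L\,dm=o(m(\Sigma))$.
\end{claim}

\begin{proof}[Proof of Claim \ref{sheet}]
If $\Phi_k(B)$ meets $B$, then $z_k\in B_1$ by Claim \ref{pull}(1). So, by Claim \ref{good}(3), each $z'\in\Sigma$ has $L=\tau_j(z')$ for some $j\le M'$. Distinct sheets with the same $L$ are disjoint, being distinct components of $F^{-L}(B)$. Thus each pair $(z',j)$ arises from at most one sheet. By Lemma \ref{kac}(1) and \eqref{MM},
\[\sum_{\text{sheets}}\int_\Sigma\Delta_L\,dm\le\sum_{j\le M'}\int_B\Delta^{(j)}\,dm\le(M')^2\lambda=o(m(B)).\]
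The sheets cover $A$, so the sum of their masses is at least $c\,m(B)$.
\end{proof}

Take such a sheet for each $n$. Since $\hat q$ has no zeros on the closed rescaled ball and $\Sigma$ shrinks, we have $q=(1+o(1))\,q(z)$ on $\Sigma$. Change variables by $\Phi$ in Claim \ref{sheet} and use Claim \ref{pull}(3). This gives
\begin{equation}\label{phase}
\int_B\Big(|\partial\Phi|^2-\Ree\big(\sigma(z)\,\bar\sigma\,(\partial\Phi)^2\big)\Big)=o(\area\Sigma),
\end{equation}
where $\sigma(z)$ is a constant of modulus one.

Consider the normalized embeddings
\[\hat\Phi_n(\zeta)=\frac{\Phi(x_n+y_n\zeta)-\Phi(\zeta_n)}{\diam\Sigma},\]
with the Euclidean diameter. Their dilatation tends to zero on compact subsets of $\HH$. So a subsequence converges locally uniformly to a univalent map $\hat\Phi:\HH\to\C$, and $\partial\hat\Phi_n\to\hat\Phi'$ weakly in $L^2_{loc}$. We may also assume that $\sigma(z)\to\sigma_0$.

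The integrand of \eqref{phase} is a non-negative real quadratic form in $\partial\Phi$, and its coefficients converge uniformly after rescaling. By weak lower semicontinuity, its limit vanishes at $\hat\Phi'$. This means that $\sigma_0(\hat\Phi')^2/\hat q$ is positive on a ball. Being holomorphic, it is constant. Therefore $\hat q$ is a constant multiple of $(\hat\Phi')^2$ on all of $\HH$, and Theorem \ref{koebe} gives
\[|\hat q(it)|\ge\tfrac12\,t^{-6}\quad\text{for all }t\ge1.\]
As $p>6$, this contradicts \eqref{limit}.
\end{proof}

\section{Standard families}\label{S:std}

The \emph{standard family} through $f=Q\circ\psi$ is obtained by varying $Q$ in $\cQ$. We now show that a small variation of $\psi$ can be compensated along it.

Given a symmetric $\mu\in L^\infty$, write $\alpha=\alpha_\mu$ and $\beta=\alpha_{Q^*\mu}$, and define
\[V_\mu=\alpha\circ Q-Q'\beta,\qquad\Lambda\mu=\beta\circ\psi-\psi'\alpha.\]
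We have $\db V_\mu=0$. By its growth at infinity, $V_\mu$ is a polynomial of degree at most $d$. The modulus of continuity of $\alpha$ shows that it satisfies \eqref{tan}, so it is tangent to $\cQ$. Moreover $V_\mu(c_i)=\alpha(Q(c_i))$, and $\|V_\mu\|\le C\|\mu\|_\infty$ for $Q$ in a bounded set.

If $Q$ moves with velocity $V_\mu$ and $\psi$ with velocity $\Lambda\mu$, then $f$ moves with velocity
\begin{equation}\label{hor}
V_\mu\circ\psi+(Q'\circ\psi)\,\Lambda\mu=\alpha\circ f-f'\alpha.
\end{equation}
Directly from the definitions,
\begin{equation}\label{dual}
\Big\langle q,\frac{\Lambda\mu}{\psi'}\Big\rangle=-\frac1\pi\int(Tq-q)\,\mu\quad\text{for all }q\in\cD.
\end{equation}
Let $w_k=(1-x^2)x^k$, and let $E_J$ be the span of $w_0,\dots,w_J$.

\begin{prop}\label{solve}
\leavevmode
\begin{enumerate}
\item There exist $\eps_1,C>0$ with the following property. Let $Q\in\cO$ with $\max_I|Q'|\ge1/4$, and let $\|\psi-\id\|_r\le\eps_1$. Then every $v\in C^r_0$ equals $\Lambda\mu$ on $I$, for some symmetric $\mu$ with $\|\mu\|_\infty\le C\|v\|_r$.
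\item Let $Q_0\circ\psi_0$ be a $C^r$ multimodal map with hyperbolic periodic orbits. There exist $J$, $C$ and a neighbourhood of $(Q_0,\psi_0)$ on which every $v\in C^r_0$ equals $\Lambda\mu+P$ on $I$, with $\mu$ symmetric, $P\in E_J$ and $\|\mu\|_\infty+\|P\|_r\le C\|v\|_r$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Proposition \ref{solve}]
We first prove that, in the two cases respectively,
\begin{align}
W(q)&\le C\|q-Tq\|_{L^1},\label{e1}\\
W(q)&\le C\Big(\|q-Tq\|_{L^1}+\sum_{k\le J}\big|\langle q,w_k/\psi'\rangle\big|\Big).\label{e2}
\end{align}
Suppose that one of these fails for every choice of constants and neighbourhood. Then we find $(Q_n,\psi_n)$ and $q_n$ with $W(q_n)=1$ and $\|q_n-T_nq_n\|_{L^1}\to0$. In the first case $\psi_n\to\id$. In the second, $(Q_n,\psi_n)\to(Q_0,\psi_0)$ and $\langle q_n,w_k/\psi_n'\rangle\to0$ for every $k$.

By Lemma \ref{error}, $\lambda_n$ is bounded. By Lemmas \ref{nearpoly}, \ref{nearf} and \ref{key}, so is $N(q_n)$. The function $|y|^{r-2-p}$ is integrable on $D$. Thus, if we show that $q_n\to0$ pointwise off $\R$, dominated convergence gives $W(q_n)\to0$, a contradiction.

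In the first case, Lemma \ref{error} gives $\lambda_n\to0$. The coefficients of $Q_n$ are bounded. Its leading coefficient is bounded away from zero, because its critical points lie in $I$ and $\max_I|Q_n'|\ge1/4$. So there is $R>4$ such that $|F_n(z)|>2R$ whenever $|z|>R$. Applying \eqref{inv2} to the indicator of $\{|z|>2R\}$ we obtain
\[\int_{R<|z|<2R}|q_n|\le\lambda_n\to0.\]
By \eqref{far} the $q_n$ form a normal family on $\C\setminus I$, so they tend to zero there.

In the second case fix $s\in(p,r-1)$. By \eqref{pair}, the $q_n$ are uniformly bounded functionals on $C^s_0$. Hence $\langle q_n,w/\psi_0'\rangle\to0$ for each polynomial $w$ vanishing at $\pm1$. Every $w\in C^{r-1}_0$ is a $C^s$ limit of such polynomials, so the same holds for all $w\in C^{r-1}_0$. Taking $w(x)=\psi_0'(x)e_x(z)$ gives $q_n(z)\to0$. This proves \eqref{e1} and \eqref{e2}.

Now let $v\in C^r_0$. By \eqref{pair}, $|\langle q,v/\psi'\rangle|\le C\|v\|_rW(q)$. By \eqref{e1} or \eqref{e2} and the Hahn--Banach theorem, there exist $\mu\in L^\infty$ and $P\in E_J$ of norm at most $C\|v\|_r$, with $P=0$ in the first case, such that
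\[\langle q,v/\psi'\rangle=-\frac1\pi\Ree\int(Tq-q)\mu+\langle q,P/\psi'\rangle\quad\text{for all }q\in\cD.\]
Since $Tq-q$ is symmetric, we may replace $\mu$ by its symmetric part, and then the integral is real. Taking $q=e_x$ and using \eqref{dual}, we obtain $v(x)=\Lambda\mu(x)+P(x)$.
\end{proof}

\section{Synchronization}\label{S:sync}

Consider a family $f_{t,\xi}=Q\circ\psi$, where $(Q,\psi)\in\cQ\times C^r$ is a $C^1$ function of $(t,\xi)\in[0,1]\times Y$ and $Y\subset\R^n$ is open.

\begin{definition}
A vector $\dot\xi\in\R^n$ is \emph{$\eps$-synchronized} at $(t,\xi)$ if there is a symmetric $\mu$ with $\|\mu\|_\infty\le\eps$ such that $f=f_{t,\xi}$ satisfies
\begin{equation}\label{sync}
\partial_tf+D_\xi f(\dot\xi)=\alpha_\mu\circ f-f'\alpha_\mu\quad\text{on }I.
\end{equation}
\end{definition}

The ball $\|\mu\|_\infty\le\eps$ is convex and weak-$*$ compact. Hence this condition is convex in $\dot\xi$ and closed in $(t,\xi,\dot\xi)$.

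\begin{lemma}[Synchronization]\label{synclemma}
Let $\xi(t)$ be a Lipschitz path on an interval of times, with velocity $\eps$-synchronized almost everywhere. Then any two of the maps $f_t=f_{t,\xi(t)}$ are conjugate on $I$ by an $e^{2\eps}$-quasiconformal homeomorphism, which matches their critical points in order.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{synclemma}]
The ball of admissible $\mu$ is compact and metrizable in the weak-$*$ topology. So the measurable selection theorem gives a measurable family $\mu_t$ satisfying \eqref{sync} for almost every $t$. Let $h_t$ be the flow of $\alpha_t=\alpha_{\mu_t}$, starting at a time $t_0$. For $x\in I$ and almost every $t$,
\[\frac d{dt}f_t(h_t(x))=\dot f_t(h_t(x))+f_t'(h_t(x))\,\alpha_t(h_t(x))=\alpha_t\big(f_t(h_t(x))\big).\]
By the uniqueness in Theorem \ref{flow}, $f_t\circ h_t=h_t\circ f_{t_0}$.

Let $c=c(t)$ be a critical point of $f_t$, of order $\ell$. Near $c$, the left side of \eqref{sync} is a constant plus $-\dot c\,f'+o(|x-c|^{\ell-1})$. The right side is a constant plus $-\alpha_t(c)f'+o(|x-c|^{\ell-1})$. Hence $\dot c=\alpha_t(c)$, that is, $c(t)=h_t(c(t_0))$.
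\end{proof}

\section{Monotonicity}\label{S:mon}

We use the theorem of Bruin and van Strien \cite{BvS}: \emph{for every $h$, the set $\{Q\in\cP:h_{top}(Q)=h\}$ is connected.}

\begin{proof}[Proof of Theorem \ref{A}]
On $[0,1]\times\cO$ consider the family
\[f_{t,Q}=Q\circ\big(\id+t(\psi_Q-\id)\big).\]
Suppose that $\max_I|Q'|>1/4$. By Proposition \ref{solve}(1) we can solve successively
\[\Lambda\mu_1=\psi_Q-\id,\qquad\Lambda\mu_{j+1}=t\,D_Q\psi_Q(V_{\mu_j}),\]
with $\|\mu_j\|_\infty\le(C\eps)^j$. For small $\eps$, the sum $\mu=\sum\mu_j$ satisfies
\[\Lambda\mu=\psi_Q-\id+t\,D_Q\psi_Q(V_\mu),\qquad\|\mu\|_\infty+\|V_\mu\|\le C_1\eps.\]
By \eqref{hor}, equation \eqref{sync} holds for this $\mu$ and the velocity $V_\mu$.

Let $\cG(t,Q)$ be the set of tangent vectors $V$ with $\|V\|\le C_1\eps$ for which some symmetric $\mu$, with $\|\mu\|_\infty\le C_1\eps$, satisfies:
\begin{itemize}
\item[(i)] $V(c_i)=\alpha_\mu(Q(c_i))$ at every critical point $c_i$ of $Q$;
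\item[(ii)] if $\max_I|Q'|>1/4$, equation \eqref{sync} holds with velocity $V$.
\end{itemize}
This set is non-empty: it contains $V_\mu$ when $\max_I|Q'|>1/4$, and $0$ otherwise. It is convex. Its graph is closed, because (ii) is imposed on an open set of parameters. So Theorem \ref{incl} applies to $\dot Q\in\cG(t,Q)$.

\emph{Solutions stay in $\cP$.} Let $Q_t$ be a solution that meets $\cP$, and let $v_i(t)$ be its critical values. By (i), $\dot v_i=\alpha_\mu(v_i)$, and we have $\alpha_\mu(\pm1)=0$. So the distance $s(t)$ between any two of the numbers $-1,1,v_1,\dots,v_b$ satisfies
\[|\dot s|\le Cs\log(e+1/s).\]
By Osgood's lemma, a distance that vanishes once vanishes always, and a positive one has a lower bound depending only on its initial value. Thus the $v_i$ stay in $I$, and the image of each lap has length bounded below. The elements of $\cP$ that obey such a bound form a compact set, since their limits still have $b+1$ laps. So solutions through a point of $\cP$ exist on all of $[0,1]$, and stay in a compact subset of $\cP$ depending only on that point.

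\emph{Entropy is constant along them.} On the open set of times where $\max_I|Q_t'|>1/4$, the entropy of $f_{t,Q_t}$ is locally constant by Lemma \ref{synclemma}. On the open set where $\max_I|Q_t'|<1/2$, the map $f_{t,Q_t}$ is a contraction and its entropy is zero. These two sets cover $[0,1]$.

For $P\in\cP$ let $\Gamma(P)\subset\cP$ be the set of values $Q_1$ of the solutions with $Q_0=P$. Solving backwards, every point of $\cP$ lies in some $\Gamma(P)$. Therefore
\[\{Q\in\cP:h_{top}(f_Q)=h\}=\bigcup_{P\in\cP,\ h_{top}(P)=h}\Gamma(P).\]
By Theorem \ref{incl}, $\Gamma$ is upper semicontinuous with non-empty connected values. Such a map sends connected sets to connected sets. Indeed, if the union splits into two disjoint relatively open parts, each $\Gamma(P)$ lies in one of them, and this splits the set of $P$ into two open parts. Conclusion (1) now follows from \cite{BvS}.

For conclusion (2), take a solution with $Q_1=Q$ and put $P=Q_0$. We have $\|Q_t-Q\|\le C_1\eps$, so $\max_I|Q_t'|>1/4$ for all $t$ if $\eps_0$ is small. Lemma \ref{synclemma} gives the conjugacy.
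\end{proof}

\begin{proof}[Proof of Corollary \ref{B}]
Let $Q_a(x)=\frac a2(1-x^2)-1$. Let $c(a)$ be the critical point of $g_a$, and define $\tilde a$ by $Q_{\tilde a}(0)=g_a(c(a))$. The map $a\mapsto\tilde a$ is $C^1$ close to the identity and takes values in $(0,4]$. By Taylor's formula,
\[g_a(c(a))-g_a(x)=(x-c(a))^2\,G(a,x),\]
with $G$ close to $a/2$ in $C^9$. Hence $g_a=Q_{\tilde a}\circ\psi_a$, where $\psi_a=(x-c(a))\sqrt{2G/\tilde a}$ is close to $x$ in $C^9$ as a function of $(a,x)$.

Take $\tilde a$ as the parameter and extend $\psi$ to the remaining parameters. We obtain a $C^8$ family of small size, so the level sets of $a\mapsto h_{top}(g_a)$ are intervals. This function is continuous \cite{MT}, and hence monotone. It is close to $0$ at $a=1$ and close to $\log2$ at $a=4$, so it is non-decreasing.
\end{proof}

\section{Conjugacy classes}\label{S:classes}

\begin{proof}[Proof of Theorem \ref{C}]
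Write $f=Q_0\circ\psi_0$. Fix $r_0$ with $7<r_0<\min\{r,8\}$, and apply Proposition \ref{solve}(2) with $r_0$ in place of $r$. This gives $J$, $C$ and a neighbourhood of $(Q_0,\psi_0)$.

Given a small $\eta>0$, choose a polynomial $\psi_1$ that fixes $\pm1$ and is $\eta$-close to $\psi_0$ in both $C^{r_0}$ and $C^k$. Let $\xi=(Q,P)$ range over a small neighbourhood $Y$ of $(Q_0,0)$ in $\cQ\times E_J$, independent of $\eta$ and identified with an open set of a Euclidean space. Put
\[f_{t,\xi}=Q\circ\big((1-t)\psi_0+t\psi_1+P\big).\]
At each $(t,\xi)$ we can write $\psi_1-\psi_0=\Lambda\mu-\dot P$, with $\dot P\in E_J$ and $\|\mu\|_\infty+\|\dot P\|\le C\eta$. By \eqref{hor}, the vector $(V_\mu,\dot P)$ is $C\eta$-synchronized and has norm at most $C'\eta$.

Let $\cG(t,\xi)$ be the set of all vectors with these two properties. For small $\eta$, Theorem \ref{incl} gives a solution $\xi(t)$ on $[0,1]$ that starts at $(Q_0,0)$ and stays within $C'\eta$ of it. Put $f_t=f_{t,\xi(t)}$. This path is continuous in $C^r$, it stays within $O(\eta)$ of $f$ in $C^k$, and $f_1$ is a polynomial. Lemma \ref{synclemma} gives the conjugacies, and in particular shows that $f_t(I)\subset I$.
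\end{proof}

\begin{proof}[Proof of Corollary \ref{D}]
The conjugacies in Theorem \ref{C} and their inverses are H\"older continuous. A periodic point is hyperbolic exactly when nearby orbits converge to it exponentially fast, either forwards or backwards. So all periodic orbits of $f_t$ are hyperbolic, and the path lies in the class of $f$.

Thus each map in the class is joined, inside the class, to a real analytic one. Clark and van Strien \cite{CvS2} prove that two real analytic maps with hyperbolic periodic orbits that belong to the same class are joined by a path of real analytic maps in that class. Concatenating the three paths proves the corollary.
\end{proof}

\appendix

\section{Proof of Proposition \ref{schw}}\label{app}

We use two known results.
\begin{itemize}
\item Ma\~n\'e's theorem \cite[Section III.5]{dMvS}. If a compact forward invariant set contains no critical points, and all its periodic points are hyperbolic repelling, then $|Df^n|\ge2$ on it for some $n$.
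\item A theorem of van Strien and Vargas \cite[Theorem C]{vSV}. Each critical point that is not in the basin of a periodic attractor has a neighbourhood such that $Sf^{n+1}(x)<0$ whenever $f^n(x)$ lies in that neighbourhood and $Df^{n+1}(x)\ne0$.
\end{itemize}
Let $\Omega$ be the union of these open neighbourhoods.

\begin{proof}[Proof of Proposition \ref{schw}]
Since $Sf\to-\infty$ at the critical points, the function $s_L=\max\{Sf,-L\}$ is continuous. It suffices to find $L$ and a continuous $u$ with $u-(u\circ f)(f')^2>s_L$ on $X$, because $u$ can then be approximated by a smooth function.

Suppose there is no such pair. By the Hahn--Banach theorem, for each $L$ there is a probability measure on $X$ that annihilates all the functions $u-(u\circ f)(f')^2$ and gives $s_L$ a non-negative integral. A weak limit $\nu$ of these measures, as $L\to\infty$, satisfies
\begin{equation}\label{auto}
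\int u\,d\nu=\int(u\circ f)(f')^2\,d\nu\quad\text{for all Borel }u\ge0,\qquad\int Sf\,d\nu\ge0.
\end{equation}
As $Sf$ is bounded above, it is $\nu$-integrable, and the critical points have measure zero. By \eqref{auto}, preimages of null sets are null. So almost every orbit stays in $X$ and avoids the critical points.

Let $Z$ be the set of points whose orbits stay in $X\setminus\Omega$. It is compact and forward invariant. It contains no critical point, since each critical point either lies in $\Omega$ or is attracted to a cycle outside $X$. By Ma\~n\'e's theorem and \eqref{auto},
\[\nu(Z)\ge\int_Z(Df^n)^2\,d\nu\ge4\nu(Z),\]
so $\nu(Z)=0$. Hence almost every orbit visits $\Omega$ infinitely often, and $\nu(\Omega)>0$.

Let $A_k$ be the set of points that first enter $\Omega$ at time $k\ge0$. Put
\[I_k=\int_{A_k}Sf^{k+1}\,d\nu,\qquad J_k=\int_{\Omega\cap f^{-1}(A_k)}(Sf^{k+1}\circ f)(f')^2\,d\nu.\]
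Both integrands are negative almost everywhere. The set $f^{-1}(A_k)$ is the disjoint union of $A_{k+1}$ and $\Omega\cap f^{-1}(A_k)$. So \eqref{auto} and the chain rule for the Schwarzian derivative give
\[I_k=I_{k+1}-\int_{A_{k+1}}Sf\,d\nu+J_k.\]
Starting from $I_0=\int_{A_0}Sf\,d\nu$, induction shows that all these terms are finite, and that
\[\sum_{k\le n}\int_{A_k}Sf\,d\nu=I_n+\sum_{k<n}J_k\le\sum_{k<n}J_k.\]
Letting $n\to\infty$ we obtain $\int Sf\,d\nu\le\sum_kJ_k$. This sum is negative because $\nu(\Omega)>0$, which contradicts \eqref{auto}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ALM} A. Avila, M. Lyubich and W. de Melo, Regular or stochastic dynamics in real analytic families of unimodal maps, \emph{Invent. Math.} 154 (2003).

\bibitem{BR} M. Benedicks and A. Rodrigues, Topological entropy for power-law unimodal maps, arXiv:2605.12238.

\bibitem{Br} H. Bruin, Non-monotonicity of entropy of interval maps, \emph{Phys. Lett. A} 202 (1995).

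\bibitem{BvS} H. Bruin and S. van Strien, Monotonicity of entropy for real multimodal maps, \emph{J. Amer. Math. Soc.} 28 (2015).

\bibitem{CdFvS} T. Clark, E. de Faria and S. van Strien, Dynamics of asymptotically holomorphic polynomial-like maps, arXiv:1804.06122.

\bibitem{CvS1} T. Clark and S. van Strien, Quasisymmetric rigidity in one-dimensional dynamics, arXiv:1805.09284.

\bibitem{CvS2} T. Clark and S. van Strien, Conjugacy classes of real analytic one-dimensional maps are analytic connected manifolds, arXiv:2304.00883.

\bibitem{DH} A. Douady and J. H. Hubbard, A proof of Thurston's topological characterization of rational functions, \emph{Acta Math.} 171 (1993).

\bibitem{dFdMP} E. de Faria, W. de Melo and A. Pinto, Global hyperbolicity of renormalization for $C^r$ unimodal mappings, \emph{Ann. of Math.} 164 (2006).

\bibitem{Fi} A. F. Filippov, \emph{Differential equations with discontinuous righthand sides}, Kluwer, 1988.

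\bibitem{GSS1} J. Graczyk, D. Sands and G. \'Swi\c{a}tek, La d\'eriv\'ee schwarzienne en dynamique unimodale, \emph{C. R. Acad. Sci. Paris} 332 (2001).

\bibitem{GSS2} J. Graczyk, D. Sands and G. \'Swi\c{a}tek, Decay of geometry for unimodal maps: negative Schwarzian case, \emph{Ann. of Math.} 161 (2005).

\bibitem{GMM} P. Guarino, M. Martens and W. de Melo, Rigidity of critical circle maps, \emph{Duke Math. J.} 167 (2018), arXiv:1511.02792.

\bibitem{GdM} P. Guarino and W. de Melo, Rigidity of smooth critical circle maps, \emph{J. Eur. Math. Soc.} 19 (2017).

\bibitem{LSvS} G. Levin, W. Shen and S. van Strien, Positive transversality via transfer operators and holomorphic motions with applications to monotonicity for interval maps, \emph{Nonlinearity} 33 (2020).

\bibitem{McM} C. McMullen, \emph{Complex dynamics and renormalization}, Ann. of Math. Studies 135, 1994.

\bibitem{dMvS} W. de Melo and S. van Strien, \emph{One-dimensional dynamics}, Springer, 1993.

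\bibitem{MT} J. Milnor and W. Thurston, On iterated maps of the interval, Lecture Notes in Math. 1342, Springer, 1988.

\bibitem{MTr} J. Milnor and C. Tresser, On entropy and monotonicity for real cubic maps, \emph{Comm. Math. Phys.} 209 (2000).

\bibitem{Re} H. M. Reimann, Ordinary differential equations and quasiconformal mappings, \emph{Invent. Math.} 33 (1976).

\bibitem{vSV} S. van Strien and E. Vargas, Real bounds, ergodicity and negative Schwarzian for multimodal maps, \emph{J. Amer. Math. Soc.} 17 (2004).

\bibitem{Ts} M. Tsujii, A simple proof for monotonicity of entropy in the quadratic family, \emph{Ergodic Theory Dynam. Systems} 20 (2000).

\end{thebibliography}

\end{document}
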